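\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\gf}{\fg_{\mathrm f}}
\newcommand{\Wf}{W_{\mathrm f}}
\newcommand{\sW}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\IC}{\mathrm{IC}}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{pro}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
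\newtheorem{re}[subsubsection]{Remark}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\numberwithin{equation}{section}

\begin{document}

\title[Hodge--Riemann relations]{Hodge--Riemann relations for Kac--Moody algebras and affine $\sW$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge--Riemann relations for the Shapovalov form on every simple module with real highest weight over a symmetrizable Kac--Moody algebra. The relevant filtration is unique and explicit. For a semisimple Lie algebra, we show that it is the filtration which localization produces from Saito's Hodge filtration. This proves the sign conjecture of Schmid and Vilonen for highest weight modules.

We then carry these relations over to simply laced affine $\sW$-algebras. As an application, we prove that the Virasoro minimal models of type $(2,2n+3)$ are graded unitary, as predicted by four dimensional superconformal field theory.
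\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Localization and Hodge theory}

Localization turns a simple highest weight module into an intersection cohomology $D$-module, and hence into a polarized Hodge module. The Kazhdan--Lusztig character formula draws on the weights of such objects. It does not use the Hodge filtration or the signs of the polarization.

Schmid and Vilonen \cite{SV} conjectured that these finer structures survive the passage to global sections. Namely, the invariant Hermitian form on the representation should be nondegenerate on each step of the Hodge filtration, and definite of alternating sign on the successive orthogonal complements. Davis and Vilonen \cite{DV1}, \cite{DV2} proved the resulting equality between signatures and Hodge numbers for Harish-Chandra modules, and deduced a criterion for unitarity. As far as we know, the Hodge--Riemann relations themselves have been verified only in special cases.

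\subsection{$\sW$-algebras}

\subsubsection{}
Dhillon and Raskin \cite{DR} extended localization to affine $\sW$-algebras, and so gave a geometric explanation of Arakawa's character formula \cite{Ara1}. After the character, the basic invariant of a simple module is its Hermitian form. One would like Hodge theory to govern this as well. However, the localization theorem of \cite{DR} is semi-infinite, and does not by itself supply a Hodge filtration.

\subsubsection{}
Physics predicts the same kind of structure. A four dimensional $\mathcal N=2$ superconformal field theory has an associated vertex algebra \cite{BLL}, which is not unitary. It should instead carry an \emph{$R$-filtration}, along which the invariant form alternates in sign. This property was formalized in \cite{ABLR} under the name \emph{graded unitarity}. For the Virasoro algebra with its PBW filtration, it is shown there that only the minimal models of type $(2,2n+3)$ can be graded unitary. These are the vertex algebras of the simplest Argyres--Douglas theories, so all of them are expected to have the property.

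\subsection{Statement of the main results}

\subsubsection{}
Let $\fg=\fn^-\oplus\fh\oplus\fn$ be a symmetrizable Kac--Moody algebra, and put $\fb=\fh\oplus\fn$. For a real weight $\lambda$, let $S$ be the Hermitian Shapovalov form on the simple module $L(\lambda)$, normalized by $S(v_\lambda,v_\lambda)=1$. We consider increasing filtrations $F_\bullet$ by $\fh$-stable subspaces which are finite on each weight space. We say that $F_\bullet$ satisfies the \emph{Hodge--Riemann relations} if, for every $p$,
\begin{equation}\label{e:HR}
(-1)^pS\ \text{ is positive definite on }\ F_p\cap F_{p-1}^{\perp}.
\end{equation}

\begin{theo}\label{t1}
For every real $\lambda$, there is a unique filtration on $L(\lambda)$ which satisfies the Hodge--Riemann relations and
\[
v_\lambda\in F_0\setminus F_{-1},\qquad \fb\cdot F_p\subset F_p,\qquad \fg\cdot F_p\subset F_{p+1}.
\]
On the weight spaces $L(\lambda)_\nu$ with $\nu\neq\lambda$, it is given recursively by
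\begin{equation}\label{e:rec}
F_pL(\lambda)_\nu=
\begin{cases}
\{m\in L(\lambda)_\nu:\ \fn\cdot m\subset F_p\}, & \text{if } |\nu+\rho|^2\leqslant|\lambda+\rho|^2,\\[2pt]
(\fn^-\cdot F_{p-1})\cap L(\lambda)_\nu, & \text{if } |\nu+\rho|^2\geqslant|\lambda+\rho|^2.
\end{cases}
\end{equation}
\end{theo}

No integrality, regularity or dominance is assumed. For affine $\fg$, the level may be negative, positive or critical. Note that \eqref{e:rec} does not involve the form. For a filtered module $M$, we write
\[
H(M)=\sum_p u^p\ch\gr^F_pM
\]
for its \emph{Hodge character}. By \eqref{e:HR}, the signature character of $L(\lambda)$ is the value of $H(L(\lambda))$ at $u=-1$.

\begin{theo}\label{t2}
Suppose that $\fg$ is finite dimensional. Realize $L(\lambda)$ as the global sections of an irreducible Hodge module on the flag variety, with dominant twist. Then the global sections of the Hodge filtration form, up to a shift, the filtration of Theorem \ref{t1}. In particular, they satisfy the Hodge--Riemann relations.
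\end{theo}

This is the conjecture of \cite{SV} for highest weight modules, with the form and the filtration normalized on the highest weight line.

\subsubsection{}\label{sss:Wsetup}
We turn to $\sW$-algebras. Let $\gf$ be a simple, simply laced Lie algebra with Coxeter number $h$. Let $\fg$ be its affinization, and $E=L(\Lambda_0)$ the basic representation. For a level $k$, put $k^+=k+h$. Let $\sW_\ell$ be the universal principal $\sW$-algebra at a real level $\ell$ with
\[
\ell^+<1,\qquad \ell^+\notin\bQ^{\leqslant0}.
\]
By Feigin--Frenkel duality, this covers all real levels with $\ell^+\notin\bQ^{\leqslant 0}\cup\{1\}$. Define $k$ by $\ell^+=k^+/(k^++1)$. By \cite{ACL}, $\sW_\ell$ is the commutant of the diagonal currents in $V^k(\gf)\otimes E$. So for real weights $\lambda$ and $\nu$ of levels $k$ and $k+1$, it acts on the space of singular vectors
\[
B(\lambda,\nu)=\bigoplus_{d\in\bZ}\big(L(\lambda)\otimes E\big)^{\fn}_{\nu-d\delta}.
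\]
The tensor product form restricts to an invariant Hermitian form on $B(\lambda,\nu)$. Put $D_u=\prod_{\alpha>0}(1-ue^{-\alpha})^{\operatorname{mult}\alpha}$.

\begin{theo}\label{t3}
Every simple highest weight $\sW_\ell$-module with real highest weight is isomorphic to some $B(\lambda,\nu)$ with $(\nu+\rho,\alpha)\geqslant0$ for all positive roots $\alpha$. For any such $\nu$, the filtration
\[
B(\lambda,\nu)\cap\big(F_pL(\lambda)\otimes E\big)
\]
satisfies the Hodge--Riemann relations. The Hodge polynomial of the $d$th summand is the coefficient of $e^{\nu-d\delta}$ in $H(L(\lambda))\cdot\ch E\cdot D_1$.
\end{theo}

For the vacuum of the $(2,2n+3)$ minimal model, we identify the analogous filtration with the PBW filtration. This gives graded unitarity.

\begin{theo}\label{t4}
Let $n\geqslant1$, and let $V$ be the simple Virasoro vertex algebra of central charge $1-3(2n+1)^2/(2n+3)$. Let $P_p\subset V$ be the span of the vectors $L_{-m_1}\cdots L_{-m_j}|0\rangle$ with $j\leqslant p$ and all $m_i\geqslant 2$. Then $P_\bullet$ satisfies the Hodge--Riemann relations for the Hermitian form with $L_m^\dagger=L_{-m}$ and $\langle 0|0\rangle=1$.
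\end{theo}

\begin{re}
For a simple affine vertex algebra whose currents have $R$-charge one, the conditions of Theorem \ref{t1} are among the axioms of graded unitarity. Thus there is exactly one candidate for the $R$-filtration, namely \eqref{e:rec}. For $k^+\leqslant0$ it is the PBW filtration, cf. Corollary \ref{c:pbw}.
\end{re}

\begin{re}
We do not prove the conjecture of \cite{SV} for Harish-Chandra modules. Theorem \ref{t3} omits the non-simply laced types, the level $\ell^+=1$ and the non-positive rational levels, because we rely on the coset theorem of \cite{ACL}. We also do not prove graded unitarity for minimal models of higher rank.
\end{re}

\subsection{Relation to other work}

\subsubsection{}
For semisimple $\fg$, signature characters of highest weight modules were computed by Yee \cite{Yee}. Those of Harish-Chandra modules were computed by Adams--van Leeuwen--Trapa--Vogan \cite{ALTV}, and those of the Virasoro algebra by Kent \cite{Kent}. These results, like the theorem of Davis--Vilonen, give the total signature on each weight space or $K$-type. They do not control the restriction of the form to the steps of a filtration. Our proof of Theorem \ref{t2} uses the vanishing and wall crossing theorems of \cite{DV1} and \cite{DV2}. The other three theorems do not use Hodge modules.

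\subsubsection{}
The Laplacian which we use is that of Kostant \cite{Kos}, in the Kac--Moody form found in \cite{Kum}. Beem and Garner \cite{BG} showed that graded unitarity splits a BRST differential into two pieces which satisfy K\"ahler identities. We use a splitting of the same kind, but in order to establish positivity.

\subsubsection{}
Constraints from graded unitarity on the $\sW_3$-algebra are studied in \cite{BK}. The series in Appendix \ref{app} are the Macdonald indices of Argyres--Douglas theories considered in \cite{BN} and \cite{Song}. The match between the index and the PBW filtration of the minimal models is due to Song \cite{Song}.

\subsection{Outline of the arguments}

\subsubsection{}
We prove Theorem \ref{t1} one weight at a time. The space $L(\lambda)_\nu$ is the initial term of the complex $C^\bullet$ computing the $\nu$-weight space of $\fn$-cohomology. The other terms involve only higher weights, so by induction they have Hodge decompositions. On these terms the differential splits as $d=d'+d''$. Kostant's Laplacian is a scalar $\gamma$, and separating this identity by Hodge degree gives the K\"ahler identities with a constant correction:
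\[
\Delta'-\Delta''=\gamma.
\]
These identities allow us to write down an orthogonal basis of the cocycles in $C^1$, and from it we read off all the signs on $C^0$.

\subsubsection{}
The same identities impose two vanishing conditions on the Hodge character. For Theorem \ref{t2}, we verify these conditions for Saito's filtration by wall crossing. For Theorem \ref{t3}, we run the induction for the cone of a Casimir operator on a tensor product. For Theorem \ref{t4}, we solve the two conditions with Rogers' polynomials and arrive at the Rogers--Selberg series.

\subsection{Organization of the paper}
Section \ref{s2} fixes notation. Section \ref{s3} contains the linear algebra, and Section \ref{s4} deduces Theorem \ref{t1}. In Section \ref{s5} we compare with localization. In Section \ref{s6} we prove Theorems \ref{t3} and \ref{t4}, using a calculation of $q$-series given in the appendix.

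\section{Preliminary material}\label{s2}

\subsection{Lie theoretic notation}

\subsubsection{}
We follow \cite{Kac}. Let $\dagger$ be the antilinear anti-involution of $\fg$ which exchanges the Chevalley generators $e_i$, $f_i$ and fixes the real form of $\fh$. The Hermitian form $(x^\dagger,y)$ is positive definite on $\fn^-$ \cite[Theorem 11.7]{Kac}. We normalize the Casimir operator $\Omega$ to act by $|\lambda+\rho|^2$ on modules of highest weight $\lambda$.

\subsubsection{}
It is convenient to allow a parabolic. Fix a set $J$ of simple roots of finite type, possibly empty. Let $\fp=\fl\oplus\fu$ be the corresponding parabolic subalgebra, and put $\fu^-=\fu^\dagger$. Our modules will lie in Category $\OO$, have real weights, and be sums of finite dimensional $\fl$-modules.

For such a module $X$ over $\fl$, we write $X_\nu$ for the space of $\fl$-highest weight vectors of weight $\nu$. For an $\fl$-character $f$, we write $[f:\nu]$ for the multiplicity of the irreducible character of highest weight $\nu$. We put
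\[
D_u=\sum_k(-u)^k\ch\Lambda^k\fu^-.
\]
For $J=\emptyset$, these are the weight space, the coefficient of $e^\nu$, and the product from the introduction.

\subsection{Polarized spaces}

\subsubsection{}
A \emph{polarized space} is a finite dimensional vector space $V$ with a Hermitian form $S$ and a finite filtration satisfying \eqref{e:HR}. By induction on $p$, it is the orthogonal direct sum of the subspaces $V^{(p)}=F_p\cap F_{p-1}^\perp$, whose elements we say have \emph{degree} $p$. The form equal to $(-1)^pS$ on $V^{(p)}$ is an inner product $\langle-,-\rangle$ on $V$. We write $A^\dagger$ for adjoints with respect to $S$, and $A^*$ for adjoints with respect to $\langle-,-\rangle$. We put $[V]=\sum_pu^p\dim V^{(p)}$.

\subsubsection{}
A map $A$ of filtered Hermitian spaces is \emph{compatible} if $AF_p\subset F_p$ and $A^\dagger F_p\subset F_{p+1}$ for all $p$. Between polarized spaces, a map $A_j$ of degree $j$ has $A_j^\dagger=(-1)^jA_j^*$, which has degree $-j$. Hence a compatible map decomposes as
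\begin{equation}\label{e:split}
A=A'+A'',\qquad A^\dagger=A'^*-A''^*,
\end{equation}
with $A'$ of degree $0$ and $A''$ of degree $-1$.

\subsubsection{}
A \emph{Hermitian module} is a $\fg$-module $M$ with a nondegenerate Hermitian form such that $S(xm,m')=S(m,x^\dagger m')$. A filtration on $M$ is \emph{polarizing} if
\[
\fp\cdot F_p\subset F_p,\qquad \fu^-\cdot F_p\subset F_{p+1},
\]
and each $M_\nu$ is polarized. Since finite dimensional $\fl$-modules with real weights are unitary, all weight spaces are then polarized.

\subsection{Kostant's Laplacian}

Let $M$ be a Hermitian module, and put $C^k(M)=\Lambda^k\fu^-\otimes M$ with the product form. Let $\partial$ be the differential computing $H_\bullet(\fu^-,M)$, and let $d=\partial^\dagger$. If $f_a$ is an orthonormal basis of root vectors of $\fu^-$, then
\begin{equation}\label{e:d}
d=\sum_a(f_a\wedge-)\otimes f_a^\dagger+d_{\fu}\otimes1,
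\end{equation}
where $d_\fu$ is the differential with trivial coefficients. Both $d$ and $\partial$ commute with $\fl$. On the finite dimensional complex $C^\bullet(M)_\nu$, one has
\begin{equation}\label{e:kos}
d\partial+\partial d=\tfrac12\big(\Omega-|\nu+\rho|^2\big),
\end{equation}
where $\Omega$ acts through $M$.

This is \cite[Theorem 3.4.2]{Kum}, where it is stated for integrable simple modules. Expressing $|\nu+\rho|^2$ through the Casimir operator of $\fl$, it becomes an identity between matrices with entries in the completed enveloping algebra. Integrable simple modules separate the elements of this algebra, so \eqref{e:kos} holds for all $M$.

\section{The K\"ahler identities}\label{s3}

In this section, we fix a bounded complex
\[
0\to C^0\xrightarrow{d}C^1\xrightarrow{d}C^2\to\cdots
\]
of finite dimensional nondegenerate Hermitian spaces. We put $\partial=d^\dagger$, and assume that $d\partial+\partial d=\gamma$ for a real number $\gamma$.

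\subsection{Extending a polarization}

Suppose that $C^1$ is filtered. Define two filtrations on $C^0$ by
\[
F^-_p=\partial(F_{p-1}C^1),\qquad F^+_p=d^{-1}(F_pC^1).
\]
A filtration $F$ on $C^0$ makes $d:C^0\to C^1$ compatible if and only if $F^-\subset F\subset F^+$. The following lemma is the heart of the paper.

\begin{lem}\label{l:ext}
Suppose that $C^k$ is polarized and $d:C^k\to C^{k+1}$ is compatible for all $k\geqslant1$, and that $d$ is injective on $C^0$.
\begin{enumerate}
\item There is a unique filtration on $C^0$ for which $C^0$ is polarized and $d$ is compatible. It equals $F^+$ if $\gamma\geqslant0$, and $F^-$ if $\gamma\leqslant0$.
\item If $\gamma=0$, then $S$ descends to $H^1(C)$. With the filtration induced from the cocycles, $H^1(C)$ is polarized.
\end{enumerate}
\end{lem}

\begin{proof}
\step1 For $k\geqslant1$, write $d=d'+d''$ and $\partial=d'^*-d''^*$ as in \eqref{e:split}. Separating $d^2=0$ by degree gives $d'^2=d''^2=d'd''+d''d'=0$. On $C^2$, put $\Delta'=d'd'^*+d'^*d'$, and define $\Delta''$ similarly. Separating $d\partial+\partial d=\gamma$ by degree gives, on $C^2$,
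\begin{equation}\label{e:kahler}
d''d'^*+d'^*d''=0,\qquad d'd''^*+d''^*d'=0,\qquad \Delta'-\Delta''=\gamma.
\end{equation}

\step2 We describe the space $Z\subset C^1$ of cocycles. Consider the graded subspaces
\[
K=\ker d'\cap\ker d''\subset C^1,\qquad T=\ker d'\cap\ker d''\subset C^2.
\]
For $y\in T$, Equation \eqref{e:kahler} gives
\[
d'd'^*y=\Delta'y,\qquad d''d'^*y=0,\qquad d'd''^*y=0,\qquad d''d''^*y=\Delta''y.
\]
In particular $d'\Delta'y=0$ and $d''\Delta'y=-d'd''d'^*y=0$, so $\Delta'$ preserves $T$. Choose an orthonormal basis $y_i$ of $T$, with $y_i$ of degree $p_i$ and
\[
\Delta'y_i=a_iy_i,\qquad \Delta''y_i=b_iy_i,\qquad a_i,b_i\geqslant0,\qquad a_i-b_i=\gamma.
\]
Let $I$ be the set of $i$ for which $a_i$ and $b_i$ are both positive. For $i\in I$, put
\[
x_i=a_i^{-1}d'^*y_i,\qquad x_i'=b_i^{-1}d''^*y_i,\qquad z_i=x_i-x_i'.
\]
Then $x_i$ has degree $p_i$ and $x_i'$ has degree $p_i+1$. Moreover $d'x_i=d''x_i'=y_i$ and $d''x_i=d'x_i'=0$. It follows that $z_i\in Z$. It also follows that all the $x_i$ and $x_i'$ are orthogonal to each other and to $K$, with $\langle x_i,x_i\rangle=a_i^{-1}$ and $\langle x'_i,x'_i\rangle=b_i^{-1}$. As they are homogeneous, they are orthogonal for $S$ as well, and
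\begin{equation}\label{e:zi}
S(z_i,z_i)=(-1)^{p_i}\Big(\frac1{a_i}-\frac1{b_i}\Big)=(-1)^{p_i+1}\frac{\gamma}{a_ib_i}.
\end{equation}

We claim that
\[
Z=K\oplus\Span\{z_i:i\in I\}.
\]
Indeed, for $z\in Z$, the vector $y=d'z=-d''z$ lies in $T$. It is in the images of both $d'$ and $d''$, so it is orthogonal to $y_i$ whenever $a_i=0$ or $b_i=0$. Thus $y=\sum_{i\in I}c_iy_i$, and $z-\sum c_iz_i$ lies in $K$.

Since the $x_i$ and $x_i'$ are homogeneous and linearly independent modulo $K$, we obtain
\begin{align}
Z\cap F_pC^1&=\bigoplus_{j\leqslant p}K^{(j)}\oplus\Span\{z_i:p_i<p\},\label{e:Z1}\\
Z\cap(F_{p-1}C^1)^\perp&=\bigoplus_{j\geqslant p}K^{(j)}\oplus\Span\{z_i:p_i\geqslant p\}.\label{e:Z2}
\end{align}
Note that $F^+_p$ is the preimage of \eqref{e:Z1} under $d$, and $(F^-_p)^\perp$ is the preimage of \eqref{e:Z2}.

\step3 Suppose that $\gamma\neq0$. Then $d:C^0\to Z$ is an isomorphism which multiplies the form by $\gamma$. Put $m_i=d^{-1}z_i$ and $U_j=d^{-1}K^{(j)}$. These are mutually orthogonal. By \eqref{e:zi}, the sign of $S$ on $m_i$ is $(-1)^{p_i+1}$. On $U_j$ the form is definite, with the sign of $(-1)^j\gamma$. By \eqref{e:Z1} and \eqref{e:Z2},
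\[
F^-_p=\bigoplus_{j<p}U_j\oplus\Span\{m_i:p_i<p\},\qquad F^+_p=F^-_p\oplus U_p.
\]
Hence $F^+$ satisfies \eqref{e:HR} if $\gamma>0$, and $F^-$ does if $\gamma<0$.

For uniqueness, let $F$ lie between $F^-$ and $F^+$ and satisfy \eqref{e:HR}. Write $F_p=F^-_p\oplus U_p'$ with $U_p'\subset U_p$. Then $U'_p$ lies in $F_p\cap F_{p-1}^\perp$, while its orthogonal complement in $U_p$ lies in $F_{p+1}\cap F_p^\perp$. As $U_p$ is definite, this forces $U_p'=U_p$ if $\gamma>0$, and $U_p'=0$ if $\gamma<0$.

\step4 Suppose that $\gamma=0$. For $z\in Z$ we have $d\partial z=-\partial dz=0$, and so $\partial z=0$ by injectivity. Therefore $dC^0$ lies in the radical of $S|_Z$. By \eqref{e:zi}, this radical is the span of the $z_i$. Conversely, put $m_i=-a_i^{-1}\partial x_i$. Since $a_i=b_i$, we have
\[
dm_i=a_i^{-1}\partial dx_i=a_i^{-1}\partial y_i=z_i.
\]
So the $m_i$ form a basis of $C^0$, and
\[
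S(m_i,m_j)=-a_i^{-1}S(x_i,z_j)=(-1)^{p_i+1}a_i^{-2}\,\delta_{ij}.
\]
Equations \eqref{e:Z1} and \eqref{e:Z2} now give $F^-_p=F^+_p=\Span\{m_i:p_i<p\}$, which satisfies \eqref{e:HR}. Finally, $K\to H^1(C)$ is an isometry, and it is a filtered isomorphism by \eqref{e:Z1}.
\end{proof}

\subsection{Euler characteristics}

\begin{lem}\label{l:euler}
In the situation of Lemma \ref{l:ext}, give $C^0$ the filtration constructed there. Put
\[
\chi'=\sum_k(-1)^k[C^k],\qquad \chi''=\sum_k(-u)^k[C^k].
\]
If $\gamma>0$ then $\chi'=0$, and if $\gamma<0$ then $\chi''=0$. If $\gamma=0$, then
\[
\chi'=\sum_k(-1)^kh_k,\qquad \chi''=\sum_k(-u)^kh_k,
\]
where $h_k$ is a Laurent polynomial in $u$ with nonnegative integer coefficients, $h_k(1)=\dim H^k(C)$, and $h_1=[H^1(C)]$.
\end{lem}

\begin{proof}
The identities \eqref{e:kahler} now hold on every $C^k$. The differential $d'$ preserves the degree $p$, and $d''$ preserves $p+k$. So $\chi'$ and $\chi''$ are the graded Euler characteristics of $d'$ and $d''$. If $\gamma>0$, then $\Delta'$ is positive definite and $d'$ is exact. If $\gamma<0$, the same holds for $d''$.

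If $\gamma=0$, then $\Delta'=\Delta''=\frac12(dd^*+d^*d)$. Their common kernel in $C^k$ is a graded subspace which computes the cohomology of each of $d$, $d'$ and $d''$. Let $h_k$ be its graded dimension. For $k=1$ this kernel is contained in $K$, and so equals $K$ by dimension.
\end{proof}

\section{The Hodge filtration on simple modules}\label{s4}

\subsection{Construction}

Let $\lambda$ be a real weight which is dominant integral for $\fl$. Put $L=L(\lambda)$ and
\[
\gamma(\nu)=\tfrac12\big(|\lambda+\rho|^2-|\nu+\rho|^2\big).
\]
Theorem \ref{t1} is the case $J=\emptyset$ of the following.

\begin{theo}\label{t:par}
There is a unique polarizing filtration on $L$ with $v_\lambda\in F_0\setminus F_{-1}$. For $\nu\neq\lambda$, it is given on $L_\nu$ by \eqref{e:rec}, with $\fu$ and $\fu^-$ in place of $\fn$ and $\fn^-$. It does not depend on $J$.
\end{theo}

\begin{proof}
Grade $L$ by \emph{depth}, the number of simple roots outside $J$ occurring in $\lambda-\nu$. The part of depth zero is a simple finite dimensional $\fl$-module. It is positive definite, and must be placed in degree $0$.

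Suppose that the filtration exists and is unique in depths less than $e$, and let $\nu$ have depth $e>0$. For $k\geqslant1$, the space $C^k(L)_\nu$ involves only the part of $L$ of depth less than $e$. We filter it by $\Lambda^k\fu^-\otimes F_pL$. Since $\Lambda^k\fu^-$ is positive definite and the Hodge decomposition is $\fl$-stable, it is polarized. By \eqref{e:d} and the inductive hypothesis, $d$ is compatible on it.

By \eqref{e:kos}, the Laplacian of $C^\bullet(L)_\nu$ is the scalar $\gamma(\nu)$. Moreover $d$ is injective on $C^0(L)_\nu=L_\nu$, because $L$ has no singular vector of weight $\nu$. So Lemma \ref{l:ext} applies.

An $\fl$-stable filtration in depth $e$ is the same as a filtration on each $L_\nu$ of that depth. The conditions that $\fu$ preserve $F_p$ on this part, and that $\fu^-$ carry $F_p$ into $F_{p+1}$ on arriving in this part, say exactly that each $d:L_\nu\to C^1(L)_\nu$ is compatible. Thus Lemma \ref{l:ext}(1) gives existence, uniqueness and the formula.

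A filtration which is polarizing for $J$ is also polarizing for $\emptyset$. So the last assertion follows from uniqueness.
\end{proof}

\subsection{First consequences}

Lemma \ref{l:euler} gives two vanishing conditions on the Hodge character.

\begin{cor}\label{c:supp}
We have $[H(L)D_1:\nu]=0$ if $\gamma(\nu)>0$, and $[H(L)D_u:\nu]=0$ if $\gamma(\nu)<0$. If $\gamma(\nu)=0$, then
\[
[H(L)D_1:\nu]=\sum_k(-1)^kh_k,\qquad [H(L)D_u:\nu]=\sum_k(-u)^kh_k,
\]
where $h_k$ has nonnegative integer coefficients and $h_k(1)=\dim H_k(\fu^-,L)_\nu$.
\end{cor}

\begin{cor}\label{c:pbw}
The PBW filtration satisfies the Hodge--Riemann relations on
\begin{enumerate}
\item the Verma modules of a semisimple Lie algebra with $\lambda$ real and $(\lambda+\rho,\alpha)\leqslant0$ for all $\alpha>0$, and
\item the simple affine vertex algebras at real levels less than or equal to the critical level.
\end{enumerate}
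\end{cor}

\begin{proof}
Take $J$ empty in (1), and equal to the set of finite simple roots in (2). Then $\gamma(\nu)\leqslant0$ for all $\fl$-highest weights $\nu$ of $L$, so the second line of \eqref{e:rec} always applies.
\end{proof}

The Segal--Sugawara operators are quadratic in $\fg$, so they raise the filtration by at most two. Above the critical level more is true.

\begin{lem}\label{l:sug}
Let $\fg$ be affine, and let $\lambda$ have level $k$ with $k^+>0$. Then for $m\geqslant1$, the Segal--Sugawara operator $L_{-m}$ sends $F_pL$ into $F_{p+1}L$.
\end{lem}

\begin{proof}
Take $J=\emptyset$. On $\gr^FL$, the algebra $\fn$ acts in degree $0$ and $\fn^-$ acts in degree $1$. Let $X$ be the operator of degree $2$ induced by $L_{-m}$. Since $[L_{-m},\fg']\subset\fg'$ for $\fg'=[\fg,\fg]$, it commutes with both actions.

Suppose $X\neq0$, and let $\nu$ be a maximal weight on which it is nonzero. If $\gamma(\nu)<0$, then by \eqref{e:rec} the space $\gr^FL_\nu$ is generated by $\fn^-$ from higher weights, contradicting maximality. So $\gamma(\nu)\geqslant0$. By maximality again, $X(\gr^FL_\nu)$ is killed by $\fn$. But its weight satisfies
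\[
\gamma(\nu-m\delta)=\gamma(\nu)+mk^+>0,
\]
and by \eqref{e:rec} there are no nonzero $\fn$-invariants of such a weight in $\gr^FL$.
\end{proof}

\section{Comparison with localization}\label{s5}

In this section $\fg$ is finite dimensional and $J=\emptyset$. We prove Theorem \ref{t2}.

\subsection{Hodge modules on the flag variety}

\subsubsection{}
We index twisted differential operators on the flag variety by their infinitesimal character $\theta$, which we take real and dominant: $(\theta,\alpha)\geqslant0$ for $\alpha>0$. Each Schubert cell gives standard, simple and costandard complex mixed Hodge modules
\[
\Delta_w(\theta)\twoheadrightarrow\IC_w(\theta)\hookrightarrow\nabla_w(\theta).
\]
We label the cells by the Weyl group so that $\Gamma(\Delta_w(\theta))$ and $\Gamma(\nabla_w(\theta))$ have the character of the Verma module of highest weight $\lambda=w\theta-\rho$. Then $\Gamma(\IC_w(\theta))$ is $L(\lambda)$ or zero, and it is nonzero for regular $\theta$. Every $L(\lambda)$ with $\lambda$ real arises in this way.

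For a Hodge module $\cM$ built from these, put $F^S_p=\Gamma(F_p\cM)$, and let $H(\cM)$ be the resulting Hodge character. By equivariance and the goodness of the Hodge filtration,
\begin{equation}\label{e:good}
\fb\cdot F^S_p\subset F^S_p,\qquad \fg\cdot F^S_p\subset F^S_{p+1}.
\end{equation}

\subsubsection{}
We use the following results of Davis and Vilonen. Below, $\varphi$ is a regular dominant integral weight. An extremal section of the corresponding line bundle cuts out the boundary of a Schubert cell in its closure.
\begin{enumerate}
\item[(A)] For dominant $\theta$, the sheaves $F_p\cM$ have no higher cohomology \cite{DV2}. Hence $H$ is additive in exact sequences, and depends only on the equivariant $K$-class of $\gr^F\cM$.
\item[(B)] The Hodge filtration is semicontinuous in the twist \cite{DV2}. By (A), this gives the following for small $s\geqslant0$ and dominant twists. After division by the exponential of the highest weight, $H(\nabla_w(\theta+s\varphi))$ is independent of $s$, and so is $H(\Delta_w(\theta-s\varphi))$.
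\item[(C)] The Jantzen filtration is the weight filtration, and its layers in $\Delta_w$ and $\nabla_w$ agree up to Tate twists \cite{BB}, \cite{DV1}. In particular, suppose $\Delta_w(\theta)$ has length two. Then the kernel $Y$ and the cokernel $Y'$ of $\Delta_w(\theta)\to\nabla_w(\theta)$ satisfy $H(Y)=uH(Y')$.
\end{enumerate}

\subsection{Proof of Theorem \ref{t2}}

For a Hodge module $\cM$ of twist $\theta$ and a weight $\nu$, put
\[
a=[H(\cM)D_u:\nu],\qquad b=[H(\cM)D_1:\nu],\qquad \gamma=\tfrac12\big(|\theta|^2-|\nu+\rho|^2\big).
\]
Call $\cM$ \emph{balanced at $\nu$} if $a=0$ in case $\gamma<0$, and $b=0$ in case $\gamma>0$. For fixed $\theta$ and $\nu$, this is a $\bZ[u^{\pm1}]$-linear condition on $H(\cM)$. It is empty if $\gamma=0$.

\step1 Suppose that $\Gamma(\cM)=L(\lambda)$ and that $\cM$ is balanced at all weights $\geqslant\nu$. Shift $F^S$ so that $v_\lambda\in F^S_0\setminus F_{-1}^S$. We claim that $F^S=F$ in weights $\geqslant\nu$.

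By induction, we may assume this in weights $>\nu$. Then \eqref{e:good} gives $F^-\subset F^S\subset F^+$ on $L(\lambda)_\nu$. If $\gamma=0$, we are done, as $F^-=F^+$. Otherwise, balance and Corollary \ref{c:supp} show that $F^S$ and $F$ have the same Hodge polynomial in weight $\nu$. One of them contains the other, so they are equal.

It therefore suffices to prove that $\Delta_w(\theta)$, $\nabla_w(\theta)$ and $\IC_w(\theta)$ are balanced at $\nu=w\theta-\rho-\beta$, for all $\theta$, $w$ and $\beta\geqslant 0$. We argue by induction on the height of $\beta$. The case $\beta=0$ is empty.

\step2 Fix $w$ and $\beta\neq0$, so that
\[
\gamma=(w\theta,\beta)-\tfrac12|\beta|^2
\]
is an affine function of $\theta$. Call $\theta$ \emph{generic} if it has no integral roots. Then $\Delta_w=\IC_w=\nabla_w$.

It is enough to treat generic $\theta$. Indeed, for any $\theta$, the twist $\theta+s\varphi$ is generic for small $s>0$, so (B) gives balance for $\nabla_w(\theta)$. If $\Gamma(\IC_w(\theta))\neq0$, the other composition factors of $\nabla_w(\theta)$ have smaller highest weights or no sections. They are balanced at $\nu$ by induction, and hence so is $\IC_w(\theta)$ by (A). The case of $\Delta_w(\theta)$ follows by (A) again.

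\step3 By (B), the functions $a$ and $b$ of generic $\theta$ are constant on alcoves. Let $\theta_0$ be a general point of a wall between two dominant alcoves, with $\gamma(\theta_0)\neq0$. On the two sides, $a$ and $b$ take the values they have for $\Delta_w(\theta_0)$ and $\nabla_w(\theta_0)$. The Hodge characters of these two modules differ by a combination of Hodge characters of simple modules with smaller highest weight, and these are balanced at $\nu$ by induction.

Thus balance propagates across the wall. The regions $\gamma<0$ and $\gamma>0$ in the dominant cone are convex. So it suffices to find one balanced generic point in each region which is nonempty.

\step4 Consider the region $\gamma<0$, which contains $\theta=0$. At $\theta=0$, only the simple module supported at the closed cell has sections, and it occurs once in $\nabla_w(0)$. Its Hodge filtration is the filtration of a delta module by order, which on sections is the PBW filtration of the Verma module. Hence $H(\nabla_w(0))$ is a power of $u$ times $e^{-\rho}/D_u$. By (B), we have $a=0$ at $s\varphi$ for small $s>0$. So balance holds throughout this region.

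\step5 Suppose that the region $\gamma>0$ is nonempty. Let $\theta_0$ be a general point of the hyperplane $\gamma=0$ in the open dominant cone, and put $\lambda=w\theta_0-\rho$. By Step 1 and induction, $F^S$ agrees with $F$ up to a shift on $L(\lambda)$ in weights $\geqslant\lambda-\beta$. So Corollary \ref{c:supp} computes $a$ and $b$ for $\IC_w(\theta_0)$.

If the Verma module of highest weight $\lambda$ is simple, its $\fn^-$-homology vanishes in weight $\lambda-\beta$. Then $a=b=0$ at $\theta_0$, and by (B) also at generic points on both sides.

Otherwise, as $\theta_0$ is general, our hyperplane is a wall $(w\theta,\check\alpha)=j$ for a positive root $\alpha$ and a positive integer $j$. Comparing equations gives $\beta=j\alpha$. The Verma module has length two, with submodule the simple Verma module of highest weight $\lambda-\beta$. Thus the homology of $L(\lambda)$ in this weight is one dimensional and lies in degree one, and for $\IC_w(\theta_0)$ we have
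\[
(a,b)=(-u^{p+1},-u^p)
\]
for some $p$. Let $u^e$ be the coefficient of $e^{\lambda-\beta}$ in $H(Y')$. By (B) and (C), on the side $\gamma<0$ we have $a=u^{e+1}-u^{p+1}$. This vanishes by Step 4, so $e=p$. On the side $\gamma>0$ we then have $b=u^e-u^p=0$. This completes the proof. \qed

\section{Singular vectors and $\sW$-algebras}\label{s6}

\subsection{Spaces of singular vectors}

We return to general $\fg$ and $J$. The next result applies in particular to the tensor product of a simple module with a unitary one.

\begin{theo}\label{t:sing}
Let $M$ be a Hermitian module with a polarizing filtration. Let $\nu$ be a weight such that
\begin{equation}\label{e:dom}
|\nu'+\rho|^2>|\nu+\rho|^2\quad\text{whenever } \nu'>\nu \text{ and } M_{\nu'}\neq0.
\end{equation}
Then the space $B\subset M_\nu$ of singular vectors is polarized, for the form and filtration induced from $M$. Moreover, $[B]=[H(M)D_1:\nu]$.
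\end{theo}

\begin{proof}
\step1 Consider the self-adjoint endomorphism
\[
\Theta=\tfrac12\big(|\nu+\rho|^2-\Omega\big)
\]
of the $\fg$-module $M$. For any $\nu'$, put $\gamma'=\frac12(|\nu+\rho|^2-|\nu'+\rho|^2)$. By \eqref{e:kos}, we have $\Theta=\gamma'-\partial d$ on $M_{\nu'}$. Hence $\Theta F_p\subset F_{p+1}$.

By \eqref{e:dom}, $\Theta$ is invertible on $M_{\nu'}$ for $\nu'>\nu$, and so on $C^k(M)_\nu$ for $k\geqslant1$. On $M_\nu$ we have $\Theta=-\partial d$. If $m\in M_\nu$ is killed by a power of $\Theta$, then so is $dm$, and therefore $dm=0$. It follows that
\begin{equation}\label{e:dec}
B=\ker(\Theta|_{M_\nu}),\qquad M_\nu=B\oplus\Theta M_\nu.
\end{equation}

\step2 Let $N=M/\ker\Theta$. This is a Hermitian module for the form $S(\Theta-,-)$. The projection $\pi:M\to N$ is adjoint to the injection $\iota:N\to M$ induced by $\Theta$. Define $F_pN=\pi(F_{p-1}M)$. Then $\fp$ preserves this filtration, $\fu^-$ raises it by at most one, and $\iota$ is compatible.

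Form the cone
\[
\cC^k=C^k(N)\oplus C^{k-1}(M),\qquad \mathbf d(n,m)=(dn,\ \iota n-dm).
\]
Its adjoint is $\mathbf d^\dagger(n,m)=(\partial n+\pi m,-\partial m)$. As $\iota$ and $\pi$ commute with $d$ and $\partial$, we find on $\cC^\bullet_{\nu'}$ that
\[
\mathbf d\mathbf d^\dagger+\mathbf d^\dagger\mathbf d=d\partial+\partial d+\Theta=\gamma'.
\]
The differential $\mathbf d$ is compatible, and it is injective on $\cC^0$.

We claim that $N_{\nu'}$ is polarized for all $\nu'\geqslant\nu$. By descending induction, $\cC^k_{\nu'}$ is polarized for $k\geqslant1$. We may assume $M_{\nu'}\neq0$, so that $\gamma'\leqslant0$. Lemma \ref{l:ext} then shows that $N_{\nu'}$ is polarized by
\[
F^-_p=\partial\big(F_{p-1}C^1(N)_{\nu'}\big)+\pi(F_{p-1}M_{\nu'})=F_pN_{\nu'},
\]
which proves the claim.

\step3 For $\nu'=\nu$ we have $\gamma'=0$, so $H^1(\cC_\nu)$ is polarized by Lemma \ref{l:ext}(2). By \eqref{e:dec}, the map $\iota:C^\bullet(N)_\nu\to C^\bullet(M)_\nu$ is injective, and its cokernel is $B$, placed in degree zero. So the cohomology of $\cC_\nu$ is concentrated in degree one, and $b\mapsto(0,b)$ is an isometry $B\simeq H^1(\cC_\nu)$.

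This isometry respects the filtrations. If $b\in F_pM$, then $(0,b)\in F_p$. Conversely, suppose that for some $y\in M_\nu$ the cocycle
\[
(0,b)+\mathbf d(\pi y)=(\pi dy,\ b+\Theta y)
\]
lies in $F_p$. Since $\pi$ is bijective on $C^1(M)_\nu$, we have $dy\in F_{p-1}$. Hence $\Theta y=-\partial dy$ lies in $F_p$, and so does $b$. This proves that $B$ is polarized.

Finally, put $\chi=[H(M)D_1:\nu]=\sum_k(-1)^k[C^k(M)_\nu]$. The corresponding sum for $N$ is $u(\chi-[B])$. Lemma \ref{l:euler} for $\cC_\nu$ gives $u(\chi-[B])-\chi=-[B]$. Therefore $\chi=[B]$.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

We use the notation of Section \ref{sss:Wsetup}, with $J=\emptyset$. Let $\Wf$, $Q$ and $r$ be the Weyl group, root lattice and rank of $\gf$. Note that $k^++1=(1-\ell^+)^{-1}$ is positive.

\subsubsection{}
Since $E$ is unitary, $F_pL(\lambda)\otimes E$ is a polarizing filtration on $L(\lambda)\otimes E$. Suppose that $\nu+\rho$ is dominant. For a nonzero sum $\beta$ of positive roots, we have
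\[
|\nu+\beta+\rho|^2-|\nu+\rho|^2=2(\nu+\rho,\beta)+|\beta|^2>0.
\]
Indeed, both terms are nonnegative. The second vanishes only for $\beta\in\bZ\delta$, and then the first is positive. So \eqref{e:dom} holds for each $\nu-d\delta$. Theorem \ref{t:sing} now gives the assertions about the filtration.

It remains to identify the simple modules.

\subsubsection{}
Recall that the simple highest weight $\sW_\ell$-modules $L_\xi$ are indexed by $\Wf$-orbits of weights $\xi$ of $\gf$. We use two results about them.

The first is Arakawa's formula \cite[Main Theorem 1]{Ara1}, see also \cite[Section 5]{DR}. Let $\Lambda+\rho=\xi+\ell^+\Lambda_0$, with $(\xi,\alpha)\notin\bZ^{>0}$ for all positive finite roots $\alpha$. Write $\ch L(\Lambda)=\sum_\beta c_\beta\ch M(\Lambda-\beta)$, where $M(-)$ denotes a Verma module. Then, up to a power of $q$,
\begin{equation}\label{e:ara}
\ch L_\xi=\sum_\beta c_\beta\,q^{n(\beta)}\prod_{i\geqslant1}(1-q^i)^{-r},
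\end{equation}
where $n(\beta)$ is the coefficient of $\delta$ in $\beta$.

The second is \cite[Main Theorems 2 and 3]{ACL}. The coset isomorphism is defined over the rational functions of $k$ with no poles outside $k^+\in\bQ^{\leqslant0}$. For irrational $k$, consider Weyl modules of levels $k$ and $k+1$ whose $\rho$-shifted highest weights have finite parts $\mu$ and $\eta$, with $\eta-\mu\in Q$. The multiplicity space of the second in the tensor product of the first with $E$ is $L_\xi$, where $\xi=\mu-\ell^+\eta$. Conventions may differ here by $\xi\mapsto-\xi$, which changes neither characters nor the set of real weights.

\subsubsection{}
Fix a real $\xi$. We find $\lambda$ and $\nu$ with $B(\lambda,\nu)\simeq L_\xi$.

\step1 After conjugating $\xi$ by $\Wf$, choose $\sigma\in Q$ so that $\xi+\sigma$ lies in the closed fundamental alcove. Put
\[
\eta=(k^++1)(\xi+\sigma),\qquad \mu=\eta-\sigma,\qquad \lambda+\rho=\mu+k^+\Lambda_0,\qquad \nu+\rho=\eta+(k^++1)\Lambda_0.
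\]
Then $\nu+\rho$ is dominant and $\xi=\mu-\ell^+\eta$. Put $\Lambda+\rho=\xi+\ell^+\Lambda_0$. For $\beta=\alpha+j\delta$ with finite part $\alpha$, define
\[
\phi(\beta)=\alpha+(\nu+\rho,\beta)\,\delta.
\]
This is a linear isometry, and one checks that
\[
(\Lambda+\rho,\phi(\beta))=(\lambda+\rho,\beta),\qquad (\nu+\rho,\beta)=(\lambda+\rho,\beta)+(\sigma,\alpha)+j.
\]
So $\phi$ is a bijection from the integral real roots of $\lambda$ to those of $\Lambda$.

Let $\Psi$ be the finite root system of real roots orthogonal to $\nu+\rho$. Its elements are integral for $\lambda$, and $\phi(\Psi)$ is the set of finite roots integral for $\Lambda$. Using the dot action of the Weyl group of $\Psi$, we may arrange that $(\lambda+\rho,\beta)\leqslant0$ for $\beta\in\Psi^+$. This changes $\xi$ only within its $\Wf$-orbit. For the weight $\Lambda$, we use a system of positive finite roots containing $\phi(\Psi^+)$, which again amounts to conjugating $\xi$. Then $\phi$ matches positive integral roots, and \eqref{e:ara} applies to $\Lambda$.

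The levels $k^+$ and $\ell^+$ have the same sign. By the character formula of Kashiwara--Tanisaki \cite{KT}, the coefficients of $\ch L(\lambda)$ in the Verma basis depend only on this sign, the positive integral roots, and their pairings with $\lambda+\rho$. Hence
\[
\ch L(\lambda)=\sum_\beta c_{\phi(\beta)}\ch M(\lambda-\beta).
\]

\step2 For $X$ in Category $\OO$ of level $k$, put $B(X)=\bigoplus_d(X\otimes E)^\fn_{\nu-d\delta}$. As in \eqref{e:dec}, each summand is a generalized eigenspace of $\Omega$ on a weight space. So $B$ is an exact functor.

The module $M(\lambda')\otimes E$ has a Verma filtration indexed by the weights of $E$. It follows that the $d$th summand of $B(M(\lambda'))$ has dimension $\dim E_{\nu-d\delta-\lambda'}$. By the lattice realization of $E$,
\[
\ch B(M(\lambda'))=q^{|\nu-\lambda'|^2/2}\prod_{i\geqslant1}(1-q^i)^{-r}.
\]
If $\lambda'=\lambda-\beta$ is linked to $\lambda$, the exponent exceeds that for $\lambda$ by $(\nu+\rho,\beta)=n(\phi(\beta))$. Comparing with \eqref{e:ara}, we see that $B(\lambda,\nu)$ and $L_\xi$ have the same character up to a power of $q$. We also see that the lowest energy line of $B(\lambda,\nu)$ is the image of that of $B(M(\lambda))$.

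\step3 The latter line is the projection of the line spanned by $v_\lambda\otimes e^{\eta-\mu}$ to an isolated eigenspace of $\Omega$. For fixed $\eta-\mu$, the character of the Zhu algebra on it is therefore a rational function of $(\mu,k)$, regular at our point. By the quoted result of \cite{ACL}, this function equals $\mu-\ell^+\eta$ when $k$ is irrational and $\mu$ is a sufficiently dominant integral weight. These points are Zariski dense. So the lowest energy line of $B(\lambda,\nu)$ has weight $\xi$.

Thus $L_\xi$ is a subquotient of $B(\lambda,\nu)$ with the same character, and the two are isomorphic. \qed

\subsection{Proof of Theorem \ref{t4}}\label{ss:vir}

Let $\gf=\mathfrak{sl}_2$ and $k^+=2/(2n+1)$. Let $J$ consist of the finite simple root, so that $\fu=t\gf[t]$. Put $M=L(k\Lambda_0)\otimes E$. The level $k$ is admissible, and by \cite[Main Theorem 1]{ACL},
\[
V\simeq M^{\gf[t]}=\bigoplus_{d\geqslant0}M^{\fu}_{(k+1)\Lambda_0-d\delta}.
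\]
The form on $M$ restricts to the standard form on $V$.

For $\nu=(k+1)\Lambda_0-d\delta$, and an $\fl$-highest weight $\nu'>\nu$ of spin $s$ and energy $d'\leqslant d$, we have
\[
|\nu'+\rho|^2-|\nu+\rho|^2=2s(s+1)+2(k^++1)(d-d')>0.
\]
So Theorem \ref{t:sing} applies. It shows that the induced filtration $F$ on $V$ satisfies the Hodge--Riemann relations. It also shows that $H(V)$ is the $\gf$-invariant part of $H(L(k\Lambda_0))\cdot D_1\cdot\ch E$. We compute this in Proposition \ref{p:app}, and find
\begin{equation}\label{e:RS}
H(V)=\frac1{(uq)_\infty}\sum_{j\geqslant0}(-1)^ju^{(n+1)j}q^{(2n+3)j(j+1)/2-j}\,(1-uq^{2j+1})\frac{(uq)_j}{(q)_j},
\end{equation}
where $(y)_j=\prod_{0\leqslant i<j}(1-yq^i)$.

The conformal vector of $V$ is a linear combination of the conformal vectors of the two factors of $M$ and a term bilinear in their currents. By Lemma \ref{l:sug}, its modes $L_{-m}$ with $m\geqslant1$ raise $F$ by at most one. Hence $P_p\subset F_p$.

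By a theorem of Feigin and Frenkel \cite{FF}, the vectors
\[
L_{-m_1}\cdots L_{-m_j}|0\rangle,\qquad m_1\geqslant\cdots\geqslant m_j\geqslant2,\qquad m_i-m_{i+n}\geqslant2,
\]
form a basis of $V$. The generating function of these partitions, with $u$ counting the parts, is the Rogers--Selberg series on the right-hand side of \eqref{e:RS} \cite[Chapter 7]{And}. So in each energy, $P_p$ contains $\dim F_p$ linearly independent vectors. Therefore $P_p=F_p$. \qed

\appendix

\section{Hodge characters at boundary level}\label{app}

We keep the notation of Section \ref{ss:vir}. Write $q=e^{-\delta}$, let $x$ be the exponential of the finite root, and omit the factors which record the level. Let $\chi_s=x^s+x^{s-1}+\cdots+x^{-s}$, and let $\langle f\rangle$ be the coefficient of $\chi_0$ in $f$. We work with power series in $q$ over $\bQ(u)[x+x^{-1}]$. Putting $\beta=uq$, we have
\[
D_u=(\beta)_\infty(\beta x)_\infty(\beta x^{-1})_\infty,\qquad \ch E=\frac{\vartheta}{(q)_\infty},\qquad \vartheta=\sum_{m\in\bZ}q^{m^2}x^m.
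\]
Let $H=H(L(k\Lambda_0))$. The purpose of this appendix is to prove the following.

\subsection{Statement and reduction}

\begin{pro}\label{p:app}
The series $\langle HD_1\vartheta\rangle/(q)_\infty$ equals the right-hand side of \eqref{e:RS}.
\end{pro}

Put $N_s=(2n+1)s(s+1)/2$.

\begin{lem}\label{l:char}
The series $H$ is the unique series with constant term $1$ such that, for all $s\geqslant0$:
\begin{enumerate}
\item $\langle HD_u\chi_s\rangle$ is divisible by $q^{N_s}$;
\item $\langle HD_1\chi_s\rangle$ is a polynomial in $q$ of degree at most $N_s$;
\item the coefficient of $q^{N_s}$ in the first is $u^s$ times that in the second.
\end{enumerate}
\end{lem}

\begin{proof}
In spin $s$ and energy $d$, we have $\gamma=k^+d-s(s+1)$, which has the sign of $d-N_s$. The admissible module $L(k\Lambda_0)$ has a BGG resolution whose $i$th term is the Weyl module of spin $i$ \cite{Ara2}. So spin $s$ occurs in its $\fu^-$-homology only in degree $s$. The three properties now follow from Corollary \ref{c:supp}.

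For uniqueness, suppose that $c(u)q^d\chi_s$ is a term of lowest order in the difference of two solutions, so that $d\geqslant1$. It is unchanged by multiplication by $D_u$ or $D_1$. Properties (1) and (2) force $d=N_s$, and so $s\geqslant1$. Then (3) gives $(u^s-1)c(u)=0$.
\end{proof}

\subsection{Rogers' polynomials}

\subsubsection{}
Put $z=x^{1/2}$ and
\[
C_m=\sum_{i=0}^m\frac{(\beta)_i(\beta)_{m-i}}{(q)_i(q)_{m-i}}\,z^{m-2i}.
\]
The matrix expressing the $C_{2j}$ in terms of the $\chi_s$ is triangular. For fixed $u$, it is regular and invertible at $q=\infty$, and it is the identity at $q=0$. The $C_{2j}$ are orthogonal for the pairing $(f,g)=\langle fgD_1/D_u\rangle$. We need three evaluations:
\begin{align}
(C_{2j},C_{2j})&=\frac{(\beta)_\infty\,(\beta^2)_{2j}}{(\beta^2)_\infty\,(q)_{2j}\,(1-\beta q^{2j})},\label{e:norm}\\
\langle C_{2j}D_1\rangle&=(-u)^jq^{j(j+1)/2}\,\frac{(\beta)_j}{(q)_j},\label{e:herm}\\
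(\vartheta,C_{2j})&=q^{j^2}\,\frac{(q)_\infty\,(\beta^2)_{2j}}{(\beta^2)_\infty\,(q)_{2j}}.\label{e:mehta}
\end{align}
The first is the norm formula \cite[Section 7.4]{GR}. The second is the constant coefficient in Rogers' expansion of $C_{2j}$ in $q$-Hermite polynomials \cite[Section 7.6]{GR}. The third is the rank one case of Cherednik's difference Macdonald--Mehta identity \cite{Che}.

\subsubsection{}
Let $\tau$ be the operator with $\tau C_m=q^{m^2/4}\beta^{m/2}C_m$, so that $\tau C_{2j}=u^jq^{j(j+1)}C_{2j}$. The following fact is familiar from the theory of double affine Hecke algebras, and we include the proof.

\begin{lem}\label{l:tau}
The matrix of $\tau$ in the basis $\chi_s$ has entries which are Laurent polynomials in $q$.
\end{lem}

\begin{proof}
Let $X$ be multiplication by $z+z^{-1}$, and let $Y$ be the Macdonald operator
\[
Yf=\frac{(\beta z-z^{-1})f(q^{1/2}z)-(\beta z^{-1}-z)f(q^{-1/2}z)}{z-z^{-1}}.
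\]
Then $YC_m=(\beta q^{m/2}+q^{-m/2})C_m$, and $XC_m$ is a combination of $C_{m+1}$ and $C_{m-1}$. Applying both sides to $C_m$, one finds
\[
\tau X\tau^{-1}=q^{1/4}\beta^{-1/2}Z,\qquad\text{where}\quad Z=\frac{q^{1/2}YX-XY}{q-1}.
\]
Explicitly,
\[
Zf=\frac{z(\beta z-z^{-1})f(q^{1/2}z)-z^{-1}(\beta z^{-1}-z)f(q^{-1/2}z)}{z-z^{-1}}.
\]
For symmetric $f$ the numerator is antisymmetric, so $Z$ introduces no denominators. The lemma follows, since $\tau(X^m\cdot1)=(q^{1/4}\beta^{-1/2}Z)^m\cdot1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:app}}

Define a linear functional and a series by
\[
\psi(f)=\langle(\tau^nf)D_1\rangle,\qquad A=\sum_{j\geqslant0}\frac{\psi(C_{2j})}{(C_{2j},C_{2j})}\,C_{2j}.
\]
We show that $H=A/D_u$ by checking the conditions of Lemma \ref{l:char}.

By \eqref{e:norm} and \eqref{e:herm}, the coefficient of $C_{2j}$ in $A$ is $(-1)^ju^{(n+1)j}q^{N_j}(1+O(q))$. Hence $A/D_u$ has constant term $1$, and
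\[
\langle A\chi_s\rangle=(-1)^su^{(n+1)s}q^{N_s}+\text{higher powers of }q.
\]
This gives (1).

By orthogonality, $\langle(A/D_u)D_1\chi_s\rangle=(A,\chi_s)=\psi(\chi_s)$. Write $\tau^n\chi_s=\sum_{s'\leqslant s}g_{s'}\chi_{s'}$. By Lemma \ref{l:tau}, the $g_{s'}$ are Laurent polynomials in $q$. By regularity at $q=\infty$, they have degree at most $ns(s+1)$, and $g_s=u^{ns}q^{ns(s+1)}$. The Jacobi triple product gives $\langle\chi_{s'}D_1\rangle=(-1)^{s'}q^{s'(s'+1)/2}$. Therefore
\[
\psi(\chi_s)=(-1)^su^{ns}q^{N_s}+\text{lower powers of }q,
\]
and this is a polynomial in $q$. This gives (2) and (3), so $H=A/D_u$.

It follows that $\langle HD_1\vartheta\rangle=(A,\vartheta)$. By \eqref{e:norm} and \eqref{e:mehta},
\[
\frac{(\vartheta,C_{2j})}{(C_{2j},C_{2j})}=q^{j^2}(1-\beta q^{2j})\frac{(q)_\infty}{(\beta)_\infty}.
\]
Using \eqref{e:herm}, we obtain
\[
\frac{\langle HD_1\vartheta\rangle}{(q)_\infty}=\frac1{(\beta)_\infty}\sum_{j\geqslant0}(-1)^ju^{(n+1)j}q^{N_j+j^2}(1-\beta q^{2j})\frac{(\beta)_j}{(q)_j}.
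\]
Since $N_j+j^2=(2n+3)j(j+1)/2-j$, this is the right-hand side of \eqref{e:RS}. \qed

\end{document}
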